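\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\Large\bfseries Derandomizing the Monte Carlo Euler scheme for Kolmogorov equations and log-concave integrals in high dimensions}
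\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic algorithms for high-dimensional Kolmogorov equations with constant diffusion.
The drift and the terminal value are neural networks with analytic activations, bounded depth, and weight matrices of bounded spectral norm.
We show that the Gaussian increments of the Euler scheme can be replaced by any random vector that has the same moments up to a polylogarithmic degree.
This yields an explicit cubature rule of quasi-polynomial size in the dimension and the inverse accuracy, without any sparsity or smallness assumption.
The proof rests on the fact that truncated Hermite expansions nearly commute with analytic activations under every such random vector.
Applied to the Langevin diffusion, the result gives deterministic quasi-polynomial approximation schemes for normalizing constants of well-conditioned log-concave generalized linear models, for Gaussian orthant probabilities with bounded condition number, and for the partition function of all Ising models that satisfy the spectral condition.
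\end{abstract}

\section{Introduction}

This article is concerned with the Kolmogorov equation
\begin{equation}\label{PDE}
\begin{split}
\partial_t u(t,x)+\mu(x)^T\nabla u(t,x)+\tfrac12\mathrm{Tr}\big(\Sigma\Sigma^T\nabla^2u(t,x)\big)&=0\quad\text{on }[0,T]\times\R^d,\\
u(T,\cdot)&=f\quad\text{on }\R^d,
\end{split}
\end{equation}
in a large dimension $d$.
We have $u(0,x)=\E[f(Z_T)]$, where $dZ_t=\mu(Z_t)dt+\Sigma\,dW_t$ and $Z_0=x$.
The usual way to compute this value is to fix a step size $h=T/N$, to run the Euler scheme
\begin{equation}\label{Euler}
X_0=x,\qquad X_{n+1}=X_n+h\mu(X_n)+\sqrt h\,\Sigma\xi_{n+1},\qquad 0\le n<N,
\end{equation}
and to average $f(X_N)$ over independent samples of a standard Gaussian vector $\xi=(\xi_1,\dots,\xi_N)\in\R^{dN}$.
If the Lipschitz constants are bounded, then accuracy $\eps$ is reached at a cost polynomial in $d$ and $1/\eps$.
For $\mu=-\nabla V$, the same recursion is the Langevin algorithm, which is used to compute integrals against $e^{-V}$; \cite{Dalalyan,DurmusMoulines}.

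Is the randomness necessary?
If the data are only known to belong to a classical smoothness class, then it is, because deterministic algorithms suffer from the curse of dimensionality; \cite{HNUW,PetrasRitter}.
These lower bounds say nothing about data that are given by short formulas, and for such data the question is one of derandomization.
Deterministic methods such as sparse grids and quasi-Monte Carlo rules obtain good dependence on $d$ by assuming that the coordinates are of decreasing importance; \cite{BungartzGriebel,DKS}.
Cubature on Wiener space uses a number of paths that is exponential in the number of time steps; \cite{LyonsVictoir}.
If $\mu$ and $f$ are neural networks, then $u$ is known to be close to a network of polynomial size, but that network is found by a probabilistic existence argument; \cite{JSW}.

The situation is similar for normalizing constants.
Randomized algorithms integrate log-concave functions in polynomial time; \cite{LovaszVempala}.
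The search for deterministic counterparts is discussed in \cite{GamarnikSmedira}.
The main tools are correlation decay \cite{Weitz}, polynomial interpolation \cite{BarvinokBook,Barvinok26}, and local simulation of Markov chains \cite{FGWWY}.
In the worst case, they need interactions that are sparse, are small in an $\ell^1$ sense, or have a special sign structure.
A test case is the Ising model with interaction matrix $J$.
Randomized algorithms are efficient as soon as the spectrum of $J$ lies in an interval of length less than one; \cite{BauerschmidtBodineau,EKZ}.
For a dense matrix with mixed signs, the deterministic quasi-polynomial algorithm of \cite{BarvinokBarvinok} asks for bounded $\ell^1$-norms of the rows, and these can exceed the spectral norm by a factor $\sqrt d$.
The algorithm of \cite{BHLLR} goes beyond this for random $J$.
We are not aware of a deterministic subexponential algorithm that works under the spectral condition alone.

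We show that bounds on spectral norms suffice in all of these problems.
In simplified form, our main result reads as follows.

\begin{theorem}[informal]\label{informal}
Let $\mu$ and $f$ be networks with at most $w$ neurons and an analytic activation such as $\tanh$, softplus, or GELU, and let $|\mu(0)|\le d$.
Suppose that their depths, the spectral norms of their weight matrices, the spectral norm of $\Sigma$, and $T$ are bounded by constants.
For every $\eps\in(0,1)$, one can construct $N$ and $y_1,\dots,y_M\in\R^{dN}$, without looking at the weights, such that
\begin{equation}\label{phi}
\phi(x)=\frac1M\sum_{i=1}^M f\big(X_N(x,y_i)\big)
\end{equation}
satisfies $|u(0,\cdot)-\phi|+|\nabla u(0,\cdot)-\nabla\phi|\le\eps$ on $[-1,1]^d$.
The construction is deterministic.
Its cost and the cost of evaluating $\phi$ are at most $\exp(c\log^6(2dw/\eps))$, where $c$ does not depend on $d$, $w$, or $\eps$.
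\end{theorem}

The precise statement is Theorem~\ref{PDE_theorem}.
For contractive drifts, our estimates are uniform in time.
In Theorem~\ref{logconcave}, we use this to compute integrals of the form $\int\exp(-|x|^2/2-\sum_j\varphi_j(a_j^Tx))dx$ to relative error $\eps$ at quasi-polynomial cost.
The Ising model under the spectral condition is a special case; see Corollary~\ref{Ising}.
We stress that the cost is quasi-polynomial and not polynomial.
Our argument also covers neither the ReLU activation nor state-dependent diffusion coefficients.

The vectors $y_i$ come from a distribution with bounded independence.
Such distributions are known to imitate truly random inputs for circuits of constant depth \cite{Bazzi,Braverman} and for polynomial threshold functions \cite{DKN,Kane}, and the proofs go through polynomial approximation.
One could try the same here by replacing each activation with a polynomial.
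However, the Euler scheme is a network of depth at least $N$, so the resulting degree would be exponential in $N$.
It is not hard to see that $f(X_N)$ is close in $L^2$ of the Gaussian measure to a polynomial of low degree.
By itself, this gives no information about a distribution supported on finitely many points.

We therefore compare the two distributions one neuron at a time.
Let $Y$ have the same low-order moments as $\xi$.
For a function $z$ of $\xi$, let $\Tc z$ be the truncated Hermite expansion of $z$, evaluated at $Y$.
The operator $\Tc$ is linear, preserves expectations, and maps $\xi$ to $Y$.
The main step is to show that
\[
\Tc\sigma(z)\approx\sigma(\Tc z)
\]
with a very small error whenever $z$ is the input of a neuron with activation $\sigma$.
Then $\Tc X_n$ nearly solves the Euler recursion driven by $Y$, and stability of the recursion finishes the proof.
The degree does not grow from one time step to the next, because the derivatives of all orders of $X_n$ with respect to the noise obey bounds that depend on neither $n$ nor $d$.

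Section~\ref{sec_transfer} proves the commutation estimate.
Section~\ref{sec_Euler} applies it to the Euler scheme and to equation \eqref{PDE}, and Section~\ref{sec_normalizing} treats normalizing constants.
The calculus that controls higher derivatives is in the appendix.

\subsection*{Notation}

We write $|\cdot|$ for the Euclidean norm and $\norm{\cdot}$ for the operator norm.
The letter $C$ stands for absolute constants, whose value may differ between occurrences.
The cost of an algorithm is its number of arithmetic operations, comparisons, and evaluations of univariate functions.
The latter are the functions appearing in the data, elementary functions, and the standard normal distribution function $\Phi$.

The vector $\xi$ is standard Gaussian, and $\norm{g}_p=\E[|g(\xi)|^p]^{1/p}$.
We denote by $g=\sum_{j\ge0}g_j$ the decomposition of $g\in L^2$ into Hermite polynomials of degree $j$.
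For complex $\rho$ with $|\rho|\le1$, the Mehler operator is $P_\rho g=\sum_j\rho^jg_j$.
It is a contraction on $L^2$, and for $\rho\in[-1,1]$ it is a contraction on every $L^p$.
If $g$ is $K$-Lipschitz and centered, then the Poincar\'e inequality and the Maurey--Pisier inequality \cite{Pisier} give
\begin{equation}\label{Pisier}
\norm{g}_2\le K,\qquad\norm{g}_4\le\norm{g}_8\le\tfrac\pi2\,105^{1/8}K\le3K.
\end{equation}

\section{Moment matching for analytic functions}\label{sec_transfer}

\subsection{Measuring analyticity}

We need a norm on higher derivatives that controls Hermite expansions and is also well-behaved under composition.
For a smooth map $F\colon\R^n\to\R^m$, we regard $D^kF(x)$ as a linear map from the Euclidean space $(\R^n)^{\otimes k}=\R^{n^k}$ to $\R^m$.
If $m=1$, then its operator norm is the Frobenius norm of the tensor of partial derivatives of order $k$.

\begin{definition}
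The majorant of a smooth map $F\colon\R^n\to\R^m$ is
\[
\Mc_F(s)=\sum_{k\ge1}[F]_k\,s^k\in[0,\infty],\qquad\text{where}\quad[F]_k=\frac1{k!}\sup_{x\in\R^n}\norm{D^kF(x)}.
\]
\end{definition}

Cauchy's method of majorants works for these norms without any dimensional factor.

\begin{lemma}\label{chain}
For smooth maps $F$ and $G$ and all $k\ge1$,
\[
[F\circ G]_k\le\sum_{r=1}^k[F]_r\sum_{\substack{k_1+\dots+k_r=k\\k_i\ge1}}[G]_{k_1}\cdots[G]_{k_r}.
\]
In particular, $\Mc_{F\circ G}(s)\le\Mc_F(\Mc_G(s))$.
\end{lemma}

\begin{definition}\label{network}
A function $\sigma\colon\R\to\R$ is \emph{admissible} if it extends holomorphically to a neighborhood of the strip $S=\{|\Im\zeta|\le1\}$ and $|\sigma'|\le1$ on $S$.
For $a\ge2$ and $w\in\N$, the class $\Nc(a,w)$ consists of all maps
\[
F=A_L\circ\sigma_L\circ A_{L-1}\circ\dots\circ\sigma_1\circ A_0
\]
with the following properties.
Each $\sigma_i$ applies an admissible function, which may depend on the coordinate, to every coordinate.
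The total number of these coordinates is at most $w$.
The maps $A_i$ are affine, and their linear parts satisfy $\prod_{i=0}^L2\max\{1,\norm{A_i}\}\le a$.
\end{definition}

\begin{example}
The identity is admissible, so skip connections are allowed.
Every function whose derivative is holomorphic and bounded on some strip around $\R$ becomes admissible after its argument and its value are rescaled.
This applies to $\tanh$, $\sin$, the logistic function, softplus, SiLU, and GELU.
Hence, a network with these activations, bounded depth, and bounded spectral norms belongs to $\Nc(a,w)$ for a constant $a$.
\end{example}

\begin{lemma}\label{network_majorant}
Let $F\in\Nc(a,w)$ and $G=A_i\circ\sigma_i\circ\dots\circ\sigma_1\circ A_0$ for some $0\le i\le L$.
Then $\Mc_G(1/a)\le1/2$.
In particular, $[F]_1\le a/2$, and $\sum_{r\ge2}[F]_rs^r\le(as)^2/2$ for $0\le s\le1/a$.
\end{lemma}

Both lemmas are proved in the appendix.

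\subsection{Polynomial approximation in $L^4$}

We will have to approximate a product of two functions in $L^2$, so each factor must be approximated in $L^4$.
Truncating the Hermite expansion is not suitable for this, since the truncation operators are not uniformly bounded on $L^4$.
Instead, we continue the Mehler operator analytically in its parameter.
Arguments of this type were used for polynomial inequalities on the discrete cube in \cite{MendelNaor,EskenazisIvanisvili}.

\begin{lemma}\label{Mehler}
Let $g\in L^4$ be real-valued, $\tau\in(0,1)$, and $\ell\in\N$.
The $L^4$-distance from $P_{1-\tau}g$ to the real polynomials of degree at most $\ell$ is at most $2\tau^{-2}e^{-\ell\tau^2/2}\norm{g}_4$.
\end{lemma}

\begin{proof}
We first show that $P_{\tanh s}$ is a contraction on $L^4$ if $s=s_1+is_2$ with $|s_2|<\pi/8$.
Consider the operators $P_{\tanh(s_1+2is_2\omega)}$ for $0\le\Re\omega\le1$.
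The argument of $\tanh$ has imaginary part of modulus less than $\pi/4$, so $|\tanh(s_1+2is_2\omega)|<1$.
Thus, these operators form an analytic family of contractions on $L^2$.
For $\Re\omega=0$, the parameter is real, and they are contractions on $L^\infty$.
Stein's interpolation theorem \cite{Stein}, applied with $L^\infty$ on $\Re\omega=0$ and $L^2$ on $\Re\omega=1$, gives the claim at $\omega=1/2$.

By density, we may assume that $g$ is a polynomial.
For $|\zeta|<1$, put $\lambda(\zeta)=\tanh(\frac12\operatorname{artanh}\zeta)$.
Since $|\Im\operatorname{artanh}\zeta|<\pi/4$, the holomorphic map
\[
G(\zeta)=P_{\lambda(\zeta)}g=\sum_j\lambda(\zeta)^jg_j=\sum_{i\ge0}G_i\zeta^i
\]
satisfies $\norm{G(\zeta)}_4\le\norm{g}_4$ on the unit disc.
Cauchy's estimate gives $\norm{G_i}_4\le\norm{g}_4$.
As $\lambda(0)=0$ and $\lambda$ has real Taylor coefficients, $G_i$ is a real polynomial of degree at most $i$.
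Let $\rho=1-\tau$ and $r=2\rho/(1+\rho^2)$.
Then $\lambda(r)=\rho$ and $1-r\ge\tau^2/2$.
Hence,
\[
\Big\|P_\rho g-\sum_{i\le\ell}G_ir^i\Big\|_4\le\frac{r^{\ell}}{1-r}\norm{g}_4\le2\tau^{-2}e^{-\ell\tau^2/2}\norm{g}_4.\qedhere
\]
\end{proof}

\begin{proposition}\label{L4}
Let $k\in\N$, $1\le K\le2^k$, and $\ell=\lceil2^{22}K^4k^5\rceil$.
If $z\colon\R^n\to\R$ satisfies $\Mc_z(1/K)\le1$, then there is a real polynomial $p$ of degree at most $\ell$ with $\norm{z-p}_4\le6K2^{-k}$.
\end{proposition}

\begin{proof}
We may assume that $z$ is centered.
It is $K$-Lipschitz, so \eqref{Pisier} applies.
Differentiating the Hermite expansion $2k$ times gives
\[
\sum_jj(j-1)\cdots(j-2k+1)\norm{z_j}_2^2=\E\big[\|D^{2k}z(\xi)\|^2\big]\le\big((2k)!\,K^{2k}\big)^2.
\]
For $j\ge4k$, the product on the left is at least $(j/2)^{2k}$.
Treating the terms with $j<4k$ separately, we find
\[
\Big(\sum_jj^{2k}\norm{z_j}_2^2\Big)^{1/2}\le(4k)^kK+2^k(2kK)^{2k}\le2(8k^2K^2)^k.
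\]
Let $\tau=(256k^2K^2)^{-1}$, $P=P_{1-\tau}$, and $e=(I-P)^kz$.
From $1-(1-\tau)^j\le\tau j$, we obtain $\norm{e}_2\le2\cdot32^{-k}$.
Moreover, $\norm{e}_8\le3K2^k$.
By H\"older's inequality,
\[
\norm{e}_4\le\norm{e}_2^{1/3}\norm{e}_8^{2/3}\le3K2^{-k}.
\]
Next, $z-e=Pg$ with $g=\sum_{i<k}(I-P)^iz$, and $\norm{g}_4\le3K2^k$.
Since $k,K\le2^k$, we have $2\tau^{-2}4^k\le2^{27k}$, while $\ell\tau^2/2\ge32k$.
So Lemma~\ref{Mehler} provides a polynomial $p$ of degree at most $\ell$ with $\norm{Pg-p}_4\le3K2^{-k}$.
\end{proof}

\subsection{The transfer operator}

\begin{assumption}\label{ass_Y}
Let $k$, $K$, and $\ell$ be as in Proposition~\ref{L4}.
Let $Y$ be a random vector in $\R^n$ such that $\E[p(Y)]=\E[p(\xi)]$ for all polynomials $p$ of degree at most $4\ell$.
\end{assumption}

For $g\in L^2$, we define the random variable
\[
\Tc g=\sum_{j\le2\ell}g_j(Y).
\]
On vector-valued functions, $\Tc$ acts component-wise.
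It maps real functions to real random variables, and $\Tc p=p(Y)$ for polynomials $p$ of degree at most $2\ell$.
By Assumption~\ref{ass_Y},
\begin{equation}\label{contraction}
\E[\Tc g]=\E[g(\xi)],\qquad\E\big[|\Tc g|^2\big]^{1/2}\le\norm{g}_2.
\end{equation}

\begin{lemma}[Products]\label{product}
Let Assumption~\ref{ass_Y} hold, and let $z,g\colon\R^n\to\R$ satisfy $\Mc_z(1/K)\le1$ and $\Mc_g(1/K)\le1$.
Then
\[
\E\big|\Tc(zg)-\Tc z\,\Tc g\big|\le144K^22^{-k}.
\]
\end{lemma}

\begin{proof}
Adding constants to $z$ and $g$ does not change the left-hand side, so we may assume both are centered.
Let $p$ and $q$ be their approximations from Proposition~\ref{L4}, and let $\eta=6K2^{-k}$.
Then $\norm{g}_4\le3K$ and $\norm{p}_4\le9K$.
Since $pq$ has degree at most $2\ell$, \eqref{contraction} gives
\[
\E\big|\Tc(zg)-p(Y)q(Y)\big|\le\norm{zg-pq}_2\le\norm{z-p}_4\norm{g}_4+\norm{p}_4\norm{g-q}_4\le12K\eta.
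\]
We also have $\Tc z\,\Tc g-p(Y)q(Y)=\Tc(z-p)\,\Tc g+\Tc p\,\Tc(g-q)$.
By the Cauchy--Schwarz inequality and \eqref{contraction}, the expected modulus of this is at most $12K\eta$ as well.
\end{proof}

To pass from products to activations, we write the activation as a superposition of resolvents.
Here it is essential that $\Tc z$ is real, as this keeps it away from the poles.

\begin{proposition}[Activations]\label{activation}
Let Assumption~\ref{ass_Y} hold, let $\sigma$ be admissible, and let $z\colon\R^n\to\R$ satisfy $\Mc_z(1/K)\le1/2$.
Then
\[
\E\big|\Tc(\sigma\circ z)-\sigma(\Tc z)\big|\le\eta_k:=800K^22^{-k/5}.
\]
\end{proposition}

\begin{proof}
For a function $\chi$ on $\R$, write $\Delta(\chi)=\Tc(\chi\circ z)-\chi(\Tc z)$.
This is linear in $\chi$ and vanishes if $\chi$ is affine.
After shifting the argument and the value of $\sigma$, we may assume that $z$ is centered and $\sigma(0)=0$.

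Let $\Im\zeta=\pm1$, $r_\zeta(t)=1/(\zeta-t)$, and $g=r_\zeta\circ z$.
We have $|r_\zeta^{(j)}|\le j!$ on $\R$.
By Lemma~\ref{chain}, the majorants of $\Re g$ and $\Im g$ at $1/K$ are at most $\sum_{j\ge1}2^{-j}=1$.
Applying $\Tc$ to the identity $\zeta g-zg=1$ yields
\[
(\zeta-\Tc z)\,\Delta(r_\zeta)=(\zeta-\Tc z)\,\Tc g-1=\Tc(zg)-\Tc z\,\Tc g.
\]
Since $|\zeta-\Tc z|\ge1$, Lemma~\ref{product} shows that
\begin{equation}\label{resolvent}
\E|\Delta(r_\zeta)|\le288K^22^{-k}.
\end{equation}

The function $\psi(\zeta)=(\sigma(\zeta)-\sigma'(0)\zeta)/\zeta^2$ is holomorphic near $S$, and $|\psi(\zeta)|\le2/|\zeta|$ on $S$.
By Cauchy's formula, for $t\in\R$,
\[
\sigma(t)=\sigma'(0)t+\frac1{2\pi i}\int_{\partial S}\psi(\zeta)\frac{t^2}{\zeta-t}\,d\zeta.
\]
For $R\ge1$, let $\sigma_R$ be given by the same formula with the integral restricted to $|\Re\zeta|\le R$.
The Cauchy--Schwarz inequality on each of the two lines gives
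\[
|\sigma(t)-\sigma_R(t)|\le\frac{t^2}{\pi}\int_{\partial S\cap\{|\Re\zeta|>R\}}\frac{|d\zeta|}{|\zeta||\zeta-t|}\le\frac{2t^2}{\pi}\sqrt{\frac{2\pi}R}\le2t^2R^{-1/2}.
\]
Hence, by \eqref{contraction} and \eqref{Pisier},
\[
\E|\Delta(\sigma-\sigma_R)|\le2R^{-1/2}\big(\norm{z}_4^2+\norm{z}_2^2\big)\le20K^2R^{-1/2}.
\]
Since $t^2/(\zeta-t)=\zeta^2r_\zeta(t)-\zeta-t$, we have $\Delta(\sigma_R)=\frac1{2\pi i}\int\psi(\zeta)\zeta^2\Delta(r_\zeta)d\zeta$.
The restricted contour has length $4R$, and $|\psi(\zeta)\zeta^2|\le4R$ on it.
So \eqref{resolvent} gives $\E|\Delta(\sigma_R)|\le740R^2K^22^{-k}$.
We conclude by taking $R=2^{2k/5}$.
\end{proof}

\begin{corollary}[Networks]\label{network_commute}
Let Assumption~\ref{ass_Y} hold, let $F\in\Nc(a,w)$, and let $X\colon\R^n\to\R^d$ satisfy $\Mc_X(1/K)\le1/a$.
Then $\E|\Tc(F\circ X)-F(\Tc X)|\le aw\eta_k$.
\end{corollary}

\begin{proof}
Let $z^0=A_0\circ X$ and $z^i=A_i\circ\sigma_i\circ z^{i-1}$, so that $z^L=F\circ X$.
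By Lemmas~\ref{chain} and~\ref{network_majorant}, each component $z$ of each $z^i$ satisfies $\Mc_z(1/K)\le1/2$.
Since $\Tc$ commutes with affine maps,
\[
\Tc z^0=A_0(\Tc X),\qquad\Tc z^i=A_i\big(\sigma_i(\Tc z^{i-1})+e_i\big),
\]
where $\sum_i\E|e_i|\le w\eta_k$ by Proposition~\ref{activation}.
The map $A_L\circ\sigma_L\circ\dots\circ A_i$ is $a$-Lipschitz.
Removing the errors $e_i$ one at a time, we find $|\Tc z^L-F(\Tc X)|\le a\sum_i|e_i|$.
\end{proof}

\section{A deterministic Euler scheme}\label{sec_Euler}

\subsection{Derivatives with respect to the noise}

\begin{assumption}\label{ass_Euler}
Let $\mu\colon\R^d\to\R^d$ and $f\colon\R^d\to\R$ belong to $\Nc(a,w)$, and let $\Sigma\in\R^{d\times d}$ satisfy $\norm{\Sigma}\le a$.
Let $h>0$ and $N\in\N$.
Suppose that the map $\Psi(x)=x+h\mu(x)$ is $\theta$-Lipschitz and that $\Gamma\ge1$ satisfies
\[
h\sum_{j=0}^{N-1}(\theta^j+\theta^{2j})\le\Gamma.
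\]
Set $K=2a^3\Gamma^{3/2}$.
\end{assumption}

The constant $\Gamma$ measures the stability of the scheme.
It stays bounded as $h\to0$ on a fixed time interval, and for contractive drifts it is bounded uniformly in time.
We fix the initial point $x$ and regard the iterates \eqref{Euler} as maps $X_n\colon\R^{dN}\to\R^d$ of the noise.

\begin{lemma}\label{Euler_majorant}
Under Assumption~\ref{ass_Euler}, we have $\Mc_{X_n}(1/K)\le1/a$ for all $0\le n\le N$.
\end{lemma}

\begin{proof}
Since $X_n$ does not depend on $\xi_{n+1}$,
\[
DX_{n+1}DX_{n+1}^T=D\Psi(X_n)\,DX_nDX_n^T\,D\Psi(X_n)^T+h\Sigma\Sigma^T.
\]
Thus, $[X_{n+1}]_1^2\le\theta^2[X_n]_1^2+ha^2$, and so $[X_n]_1\le a\sqrt\Gamma$ for all $n$.
Put
\[
s=\frac{a\sqrt\Gamma}K=\frac1{2a^2\Gamma},\qquad H_n=\sum_{j\ge2}[X_n]_jK^{-j}.
\]
Then $\Mc_{X_n}(1/K)\le s+H_n$ and $2s\le1/a$.
It remains to show by induction that $H_n\le s$.
We have $H_0=0$.
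The maps $X_{n+1}$ and $\Psi\circ X_n$ differ by a linear map, and $[\Psi]_r=h[\mu]_r$ for $r\ge2$.
If $H_n\le s$, then Lemmas~\ref{chain} and~\ref{network_majorant} therefore give
\[
H_{n+1}\le\theta H_n+h\sum_{r\ge2}[\mu]_r(2s)^r\le\theta H_n+2ha^2s^2.
\]
If $H_0,\dots,H_n\le s$, we can iterate this bound to find $H_{n+1}\le2\Gamma a^2s^2=s$.
\end{proof}

\subsection{Weak error under moment matching}

The degree in the next theorem depends on $d$ and $N$ only through $a$, $w$, and $\Gamma$.

\begin{theorem}\label{fooling}
Let Assumption~\ref{ass_Euler} hold and let $\eps\in(0,1)$.
There is an explicit integer
\[
D\le Ca^{12}\Gamma^6\log^5(a\Gamma w/\eps),
\]
depending only on $a$, $\Gamma$, $w$, and $\eps$, with the following property.
If $Y$ is a random vector in $\R^{dN}$ whose moments up to degree $D$ are standard Gaussian, then, for every initial point,
\[
\big|\E[f(X_N(Y))]-\E[f(X_N(\xi))]\big|\le\eps.
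\]
\end{theorem}

\begin{proof}
Let $k=\lceil5\log_2(800K^3w/\eps)\rceil$ and $D=4\ell$ with $\ell$ as in Proposition~\ref{L4}.
Then $K\le2^k$, so Assumption~\ref{ass_Y} holds.
Applying $\Tc$ to \eqref{Euler} gives
\[
\Tc X_{n+1}=\Psi(\Tc X_n)+\sqrt h\,\Sigma Y_{n+1}+he_n,\qquad e_n=\Tc(\mu\circ X_n)-\mu(\Tc X_n).
\]
By Lemma~\ref{Euler_majorant} and Corollary~\ref{network_commute}, $\E|e_n|\le aw\eta_k$.
The sequence $X_n(Y)$ has the same initial value and solves the same recursion without the terms $e_n$.
Hence,
\[
\E|\Tc X_N-X_N(Y)|\le h\sum_{n<N}\theta^{N-1-n}\,\E|e_n|\le\Gamma aw\eta_k.
\]
We use Corollary~\ref{network_commute} once more, now for $f$, to obtain
\[
\E\big|\Tc(f\circ X_N)-f(X_N(Y))\big|\le aw\eta_k+a^2\Gamma w\eta_k\le Kw\eta_k\le\eps.
\]
Finally, $\E[\Tc(f\circ X_N)]=\E[f(X_N(\xi))]$ by \eqref{contraction}.
\end{proof}

We turn this into a finite rule with the classical construction of $D$-wise independent variables from polynomials over a finite field; \cite{Joffe}.

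\begin{corollary}\label{cubature}
Given $d$, $N$, $a$, $\Gamma$, $w$, and $\eps\in(0,1)$, one can deterministically construct $y_1,\dots,y_M\in\R^{dN}$ such that
\[
\Big|\frac1M\sum_{i=1}^Mf(X_N(y_i))-\E[f(X_N(\xi))]\Big|\le\eps
\]
for all data satisfying Assumption~\ref{ass_Euler} and every initial point.
The cost of the construction and of evaluating the sum is at most $\exp\big(Ca^{12}\Gamma^6\log^6(a\Gamma wdN/\eps)\big)$.
\end{corollary}

\begin{proof}
Let $n=dN$, let $D$ be the degree from Theorem~\ref{fooling} for the accuracy $\eps/2$, and let $q>\max\{n,2\}$ be prime.
For $c\in\{0,\dots,q-1\}$, compute by bisection a number $t_c$ within $1/q$ of $\Phi^{-1}((c+\frac12)/q)$.
To each of the $M=q^D$ polynomials $Q$ of degree less than $D$ over $\mathbb F_q$, we assign the node $y^Q=(t_{Q(1)},\dots,t_{Q(n)})$.

For the analysis, take $Q$ uniformly at random, and take independent uniform variables $U_1,\dots,U_n$ on $(0,1)$.
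The variables $Y^j=\Phi^{-1}((Q(j)+U_j)/q)$ are standard Gaussian, and any $D$ of them are independent.
So Theorem~\ref{fooling} applies to $Y=(Y^1,\dots,Y^n)$.

The quantiles $\Phi^{-1}(c/q)$ divide $\R$ into $q$ intervals of probability $1/q$.
The bounded ones have total length at most $2\sqrt{2\log q}$.
Together with the rounding of $t_c$, they contribute at most $C\sqrt{\log q}/q$ to $\E|Y^j-t_{Q(j)}|$.
The two unbounded ones contribute at most $Cq^{-1/2}$ by the Cauchy--Schwarz inequality.
The map $f\circ X_N$ is $K$-Lipschitz by Lemma~\ref{Euler_majorant}.
Thus,
\[
\E\big|f(X_N(Y))-f(X_N(y^Q))\big|\le CKnq^{-1/2}.
\]
This is at most $\eps/2$ for a prime $q$ of order $(Kn/\eps)^2$.
Each node is processed at a cost polynomial in $q$, $D$, and $w$.
\end{proof}

\subsection{Approximation of the PDE solution}

We can now prove the precise version of Theorem~\ref{informal}.

\begin{theorem}\label{PDE_theorem}
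Let $T,R\ge1$ and $\eps\in(0,1)$.
Suppose that $\mu,f\in\Nc(a,w)$, $\norm{\Sigma}\le a$, and $|\mu(0)|\le R$.
There are $N$ and $y_1,\dots,y_M\in\R^{dN}$, depending only on $d$, $a$, $w$, $T$, $R$, and $\eps$, such that the function $\phi$ in \eqref{phi} satisfies
\[
\sup_{|x|\le R}\big(|u(0,x)-\phi(x)|+|\nabla u(0,x)-\nabla\phi(x)|\big)\le\eps.
\]
The nodes and any value of $\phi$ can be computed deterministically at a cost of at most
\[
\exp\big(e^{CaT}\log^6(2dwR/\eps)\big).
\]
\end{theorem}

\begin{proof}
Let $h=T/N\le1$.
Assumption~\ref{ass_Euler} holds with $\theta=1+ah$ and $\Gamma=2Te^{2aT}$.
Let $|x|\le R+1$, so that $|\mu(x)|\le3aR$.
By Gr\"onwall's inequality, $\E|Z_t-x|\le(3aRT+a\sqrt{dT})e^{aT}$ for $t\le T$.
It follows that $\E|Z_t-Z_s|\le e^{CaT}R\sqrt{dh}$ if $|t-s|\le h$.
If we drive the scheme by the increments of $W$, then
\begin{equation}\label{one_step}
\E|X_{n+1}-Z_{(n+1)h}|\le\theta\,\E|X_n-Z_{nh}|+a\int_{nh}^{(n+1)h}\E|Z_s-Z_{nh}|\,ds.
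\end{equation}
Consequently, $|u(0,x)-\E[f(X_N(x,\xi))]|\le e^{CaT}R\sqrt{dh}$.
Given $\eta\in(0,1)$, this is at most $\eta/2$ for some $N\le e^{CaT}dR^2\eta^{-2}$.
With the nodes from Corollary~\ref{cubature} for the accuracy $\eta/2$, the function $v=u(0,\cdot)-\phi$ satisfies $|v(x)|\le\eta$ for $|x|\le R+1$.

For the gradient, we fix the noise and regard $X_n$ as a function of $x$.
Lemma~\ref{chain} gives $[X_n]_1\le\theta^n$ and $[X_{n+1}]_2\le\theta[X_n]_2+ha^2[X_n]_1^2$.
So $f\circ X_N$ has an $H$-Lipschitz gradient with $H=e^{CaT}$, for all $N$ and all values of the noise.
This property passes to averages and to pointwise limits, and hence to $\phi$ and $u(0,\cdot)$.
Taylor's formula with a step of length $\sqrt\eta$ now gives $|\nabla v(x)|\le(2+H)\sqrt\eta$ for $|x|\le R$.
We take $\eta=\eps^2/(3+H)^2$.
The cost bound follows from Corollary~\ref{cubature}.
\end{proof}

\section{Normalizing constants}\label{sec_normalizing}

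\subsection{Log-concave densities}

Let $A\in\R^{m\times d}$ have rows $a_1^T,\dots,a_m^T$.
We want to compute
\[
\mathcal Z=\E\big[e^{-U(\xi)}\big]=(2\pi)^{-d/2}\int_{\R^d}e^{-|x|^2/2-U(x)}dx,\qquad U(x)=\sum_{j=1}^m\varphi_j(a_j^Tx).
\]

\begin{assumption}\label{ass_U}
Let $b,B\ge1$.
Each $\varphi_j\colon\R\to\R$ extends holomorphically to a neighborhood of the strip $\{|\Im\zeta|\le1/b\}$, on which $|\varphi_j''|\le b$.
We can evaluate $\varphi_j$ and $\varphi_j'$, and $\varphi_j(0)=0$ and $|\varphi_j'(0)|\le B$.
Moreover, $\norm{A}\le b$ and $I+\nabla^2U\succeq b^{-1}I$ on $\R^d$.
\end{assumption}

For instance, $\varphi_j(t)=\log((1+e^{-t})/2)$ gives, up to the factor $2^m$, the marginal likelihood of logistic regression with a Gaussian prior.
In this case, the assumption holds with $B=1$ and $b=\max\{C,\norm{A}\}$.

\begin{theorem}\label{logconcave}
Let Assumption~\ref{ass_U} hold, let $\eps\in(0,1)$, and put $\Lambda=2bBdm/\eps$.
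A deterministic algorithm computes $\log\mathcal Z$ up to an additive error $\eps$ at a cost of at most $\exp(Cb^{42}\log^6\Lambda)$.
\end{theorem}

\begin{proof}
We use thermodynamic integration.
For $\beta\in[0,1]$, let $V_\beta(x)=|x|^2/2+\beta U(x)$, and let $\pi_\beta$ be the probability measure with density proportional to $e^{-V_\beta}$.
We have $b^{-1}I\preceq\nabla^2V_\beta\preceq2b^3I$.
The minimizer $x_\beta$ of $V_\beta$ satisfies $|x_\beta|\le b|\nabla V_\beta(0)|\le b^2B\sqrt m$.
Integration by parts gives
\[
\int|x-x_\beta|^{p+2}d\pi_\beta\le b(d+p)\int|x-x_\beta|^pd\pi_\beta\quad(p=0,2),\qquad\int|\nabla V_\beta|^2d\pi_\beta\le2b^3d.
\]
In particular, $\int|x|^4d\pi_\beta\le\Lambda^C$.

The function $\beta\mapsto\log\E[e^{-\beta U(\xi)}]$ vanishes at $0$ and has the derivative $-\int U\,d\pi_\beta$.
Its second derivative is the variance of $U$ under $\pi_\beta$.
This is at most $\Lambda^C$ because $|\varphi_j(t)|\le B|t|+bt^2$.
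By using a Riemann sum, it therefore suffices to compute $\int U\,d\pi_\beta$ to accuracy $\eps/2$ for $\Lambda^C$ values of $\beta$.
We fix one such value.

The function $U$ need not be Lipschitz, so we first replace it by
\[
U_R(x)=\sum_{j=1}^m\varphi_j\big(R\sin(a_j^Tx/R)\big),\qquad R\ge1.
\]
We have $|\varphi_j(t)-\varphi_j(R\sin(t/R))|\le(B+b|t|)|t|^3R^{-2}$.
Hence, $\int|U-U_R|d\pi_\beta\le\eps/4$ for some $R\le\Lambda^C$.
For $\zeta\in S$, the point $R\sin(\zeta/(2bR))$ has modulus at most $2R$ and imaginary part of modulus at most $R\sinh(1/(2bR))\le1/b$.
So the functions
\[
\zeta\mapsto(B+2bR)^{-1}\varphi_j\big(R\sin(\zeta/(2bR))\big)
\]
are admissible.
With the weight matrices $2bA$ and $m^{-1/2}(1,\dots,1)$, they define a network $f\in\Nc(8b^2,m)$ such that $U_R=\sqrt m(B+2bR)f$.
It remains to compute $\int f\,d\pi_\beta$ to an accuracy $\eta=\Lambda^{-C}$.

Consider the Euler scheme with $x=0$, $\Sigma=\sqrt2I$, and
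\[
\mu(x)=-\nabla V_\beta(x)=-x-\beta\sum_{j=1}^m\varphi_j'(a_j^Tx)a_j.
\]
The functions $\zeta\mapsto\varphi_j'(\zeta/b)$ are admissible.
Adding $d$ identity neurons, we see that $\mu\in\Nc(a,d+m)$ with $a=16b^3$.
For $h\le1/(2b^3)$, Assumption~\ref{ass_Euler} holds with $\theta=1-h/b$ and $\Gamma=2b$, for every $N$.

We bound the bias by the usual synchronous coupling; compare \cite{Dalalyan,DurmusMoulines}.
Let $Z$ be the diffusion started from its invariant measure $\pi_\beta$.
For $|t-s|\le h$, we have $\E|Z_t-Z_s|\le h\sqrt{2b^3d}+\sqrt{2dh}\le3\sqrt{dh}$.
Iterating \eqref{one_step} yields
\[
\Big|\E[f(X_N(\xi))]-\int f\,d\pi_\beta\Big|\le a\big(e^{-Nh/b}\,\E|Z_0|+3ab\sqrt{dh}\big).
\]
This is at most $\eta/2$ for suitable $h$ and $N$ with $1/h,N\le\Lambda^C$.
Finally, Corollary~\ref{cubature} computes $\E[f(X_N(\xi))]$ to accuracy $\eta/2$.
Since $a^{12}\Gamma^6\le Cb^{42}$, the total cost is as claimed.
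\end{proof}

We have not tried to optimize the exponents.
The cost remains quasi-polynomial if $b$ is polylogarithmic in the dimension.

\subsection{Spin systems and Gaussian orthant probabilities}

The Hubbard--Stratonovich transform turns a quadratic interaction into an integral of the form treated above.
We follow Bauerschmidt and Bodineau \cite{BauerschmidtBodineau}, who observed that the resulting density is strongly log-concave under a spectral condition.
The single-site measures need no regularity.

\begin{proposition}\label{spins}
Let $\nu_1,\dots,\nu_d$ be probability measures on $\R$ with means in $[-B,B]$, where $B\ge1$.
Suppose that the functions $\psi_j(t)=\log\int e^{ts}\nu_j(ds)$ are finite, satisfy $\psi_j''\le1$ on $\R$, and can be evaluated together with their derivatives.
Let $\delta,\eps\in(0,1)$, and let $J$ be a symmetric matrix with $0\preceq J\preceq(1-\delta)I$.
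Then a deterministic algorithm computes
\[
\log\int_{\R^d}e^{s^TJs/2}\,\nu_1(ds_1)\cdots\nu_d(ds_d)
\]
up to an additive error $\eps$ at a cost of at most $\exp\big(C\delta^{-42}\log^6(2Bd/(\delta\eps))\big)$.
\end{proposition}

\begin{proof}
Compute a Cholesky factorization $J=AA^T$.
Since $e^{s^TJs/2}=\E[e^{s^TA\xi}]$, the integral equals $\mathcal Z$ for $\varphi_j=-\psi_j$.
We have $\norm{A}\le1$ and $I+\nabla^2U\succeq I-A^TA\succeq\delta I$.

It remains to extend $\psi_j$ to a strip.
Fix $t\in\R$.
Let $s$ have the law $e^{ts-\psi_j(t)}\nu_j(ds)$, and put $\bar s=s-\E[s]$.
Then $\E[\bar s^2]=\psi_j''(t)\le1$.
For $v\in\R$, the number $\chi=\E[e^{iv\bar s}]$ therefore satisfies $|\chi-1|\le v^2/2$.
So the Laplace transform of $\nu_j$, which is entire, has no zeros in $\{|\Im\zeta|<\sqrt2\}$, and $\psi_j$ extends to this strip.
For $|v|\le1$,
\[
|\psi_j''(t+iv)|=\left|\frac{\E[\bar s^2e^{iv\bar s}]}{\chi}-\frac{\E[\bar se^{iv\bar s}]^2}{\chi^2}\right|\le6.
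\]
Thus, Assumption~\ref{ass_U} holds with $b=6/\delta$, and Theorem~\ref{logconcave} applies.
\end{proof}

\begin{corollary}\label{Ising}
Let $\delta,\eps\in(0,1)$.
Each of the following quantities can be computed deterministically within a factor $e^{\pm\eps}$ at a cost of at most $\exp\big(C\delta^{-42}\log^6(2d/(\delta\eps))\big)$.
\begin{enumerate}
\item[\rm(i)] The Ising partition function $\sum_{s\in\{-1,1\}^d}\exp(s^TJs/2+v^Ts)$, for any $v\in\R^d$ and any symmetric $J$ with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\delta$.
\item[\rm(ii)] The probability that a centered Gaussian vector in $\R^d$ has only non-negative coordinates, if its covariance matrix has condition number at most $1/\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Adding a multiple of $I$ to $J$ changes the sum by a known factor.
We first make the trace zero, so that $\norm{J}\le1$.
After locating $\lambda_{\min}(J)$ to within $\delta/2$ by bisection and shifting again, we may assume $0\preceq J\preceq(1-\delta/2)I$.
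Apply Proposition~\ref{spins} with $\nu_j(\{\pm1\})=e^{\pm v_j}/(2\cosh v_j)$.
Here $B=1$ and $\psi_j''(t)=\cosh^{-2}(t+v_j)\le1$.

(ii) Let $Q$ be the inverse of the covariance matrix.
The probability does not change if $Q$ is multiplied by a positive constant.
After locating $\lambda_{\max}(Q)$ to within a factor two, we may therefore assume $(\delta/2)I\preceq Q\preceq I$.
Let $J=I-Q$, and let $\nu_j$ be the standard Gaussian measure conditioned on $[0,\infty)$.
The probability equals $2^{-d}\sqrt{\det Q}$ times the integral in Proposition~\ref{spins}.
We have $B=1$ and $\psi_j(t)=t^2/2+\log(2\Phi(t))$.
Since $\Phi$ is log-concave, $\psi_j''\le1$.
\end{proof}

Part (i) holds for every fixed $\delta>0$, for dense matrices with arbitrary signs, and for all external fields.
It thus covers the range of the spectral condition of \cite{BauerschmidtBodineau,EKZ} with a deterministic algorithm.

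\appendix

\section{Calculus of majorants}

\begin{proof}[Proof of Lemma~\ref{chain}]
Let $\mathrm{Sym}$ be the orthogonal projection of $(\R^n)^{\otimes k}$ onto the symmetric tensors.
Composing the Taylor expansions of $F$ and $G$ gives Fa\`a di Bruno's formula in the form
\[
\frac{D^k(F\circ G)(x)}{k!}=\sum_{r=1}^k\frac{D^rF(G(x))}{r!}\sum_{\substack{k_1+\dots+k_r=k\\k_i\ge1}}\left(\frac{D^{k_1}G(x)}{k_1!}\otimes\dots\otimes\frac{D^{k_r}G(x)}{k_r!}\right)\mathrm{Sym}.
\]
The operator norm of a tensor product of linear maps between Euclidean spaces is the product of their operator norms.
This proves the first claim.
The second follows by multiplying with $s^k$ and summing over $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{network_majorant}]
If $\sigma$ is admissible, then Cauchy's estimate for $\sigma'$ gives $|\sigma^{(k)}|\le(k-1)!$ on $\R$.
The derivative $D^k\sigma_i(x)$ of a layer of activations maps a tensor $(t_{j_1\dots j_k})$ to the vector of its diagonal entries $t_{j\dots j}$, each multiplied by the $k$-th derivative of an admissible function.
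Hence, $[\sigma_i]_k\le1/k$, whatever the width of the layer.
In particular, $\Mc_{\sigma_i}(s)\le2s$ for $0\le s\le1/2$.
For an affine map, $\Mc_{A_i}(s)=\norm{A_i}s$.
By Lemma~\ref{chain} and induction on $i$,
\[
\Mc_G(1/a)\le\frac{2^i}a\prod_{j=0}^i\max\{1,\norm{A_j}\}\le\frac12.
\]
Taking $i=L$, we obtain $[F]_1\le a/2$ and $\sum_{r\ge2}[F]_rs^r\le(as)^2\Mc_F(1/a)\le(as)^2/2$ for $s\le1/a$.
\end{proof}

\end{document}
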